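\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Equilibration in the Spatially Inhomogeneous Kac Model,\\ Uniformly in the Number of Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

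\begin{abstract}
We study a Kac model in which $N$ particles fly freely on the three-dimensional torus, and pairs within distance $\delta$ undergo hard-sphere collisions that conserve momentum and energy. Let $1/\nu$ be the mean free path. We prove that every observable relaxes exponentially in $L^2$ on the time scale $\nu+1/\nu$, up to an error $C(1+\nu)e^{-cN\delta^3}$ times its supremum norm. The constants do not depend on $N$, $\delta$ or $\nu$, and the only density assumption is $N\delta^3\ge C\log N$. This is the counterpart of Kac's spectral gap conjecture for a gas with positions, and it holds uniformly in the local limit $\delta\to0$. We construct observables showing that the time scale is optimal when $\nu$ is not too large, and that some error term is unavoidable. We also prove a true spectral gap, uniform in $N$, when the spatial collision kernel is bounded above and below.
\end{abstract}

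\section{Introduction}

The model proposed by Kac in \cite{Kac} replaces the dynamics of a dilute gas by a random walk on its velocities. Positions are discarded, and randomly chosen pairs collide. Kac hoped to understand the trend to equilibrium of the Boltzmann equation through this linear model, and he conjectured that its generator has a spectral gap in $L^2$ that does not close as the number $N$ of particles grows. Janvresse \cite{Jan} proved the conjecture, and the gap was computed in \cite{CCL03,Mas}. Momentum conserving collisions were treated in \cite{CGL}. The physical case of hard spheres in three dimensions was settled by Carlen, Carvalho and Loss \cite{CCL}.

Other distances to equilibrium have been studied as well. Entropy production is the subject of \cite{Vil03,Ein,GWX}. Mischler and Mouhot \cite{MM} obtained relaxation in Wasserstein distance uniformly in $N$, and mixing in total variation was analyzed in \cite{PS,JM}. Tossounian \cite{Tos}, whose paper is our starting point, used the $L^2$ gap to prove convergence in the Fourier metric $d_2$. He also built states whose distance to equilibrium hardly changes for a time of order one. All of these works concern a spatially homogeneous gas. The aim of this paper is to answer Kac's question when the particles have positions and collide only with their neighbors.

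\medskip

Let $\TT=\RR^3/\ZZ^3$, and for $y\in\TT$ let $|y|$ be the distance from $y$ to $0$. A state is a point $(x,v)$ of
\[
\Omega=\TT^N\times\Big\{v\in(\RR^3)^N:\ \sum_i v_i=0,\ \sum_i|v_i|^2=3N\Big\}.
\]
A collision of particles $i$ and $j$ leaves the positions alone and replaces $v_i,v_j$ by
\[
v_i^*=\frac{v_i+v_j}{2}+\frac{|v_i-v_j|}{2}\,\sigma,\qquad v_j^*=\frac{v_i+v_j}{2}-\frac{|v_i-v_j|}{2}\,\sigma ,
\]
with $\sigma$ uniform on $S^2$. Let $Q_{ij}f$ be the average of $f$ over this collision. Fix a range $0<\delta\le1/4$ and a collision frequency $\nu>0$, and set $m=N\delta^3$. A particle typically has about $m$ neighbors. The generator of the gas is
\begin{equation}\label{eq:gen}
\cL=\sum_i v_i\cdot\nabla_{x_i}+\nu S,\qquad S=\frac1m\sum_{i<j}\one\{|x_i-x_j|\le\delta\}\,|v_i-v_j|\,(Q_{ij}-I).
\end{equation}
The mean free time and the mean free path are of order $1/\nu$. When $N\to\infty$ and $\delta\to0$, the formal kinetic limit is the spatially inhomogeneous Boltzmann equation for hard spheres, with Knudsen number of order $1/\nu$.

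We use the following notation.
\begin{itemize}
\item $\PP$ is the uniform probability measure on $\Omega$, which is invariant. We write $\EE$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for its expectation, inner product and $L^2$ norm. Each $Q_{ij}$ is an orthogonal projection.
\item $\cE(f)=-\langle f,Sf\rangle$ is the Dirichlet form of the collisions.
\item $U_sf(x,v)=f(x+sv,v)$ is the unitary group of free flight.
\item $\Pi f=\EE[f\mid X]$, where $X=\sum_ix_i\in\TT$. The total momentum is zero, so $X$ is conserved and $\Pi$ commutes with $e^{t\cL}$. If $f$ is a sum of terms, each depending on fewer than $N$ positions, then $\Pi f=\EE f$.
\item $\tau=\nu+1/\nu$. The letters $C$ and $c$ denote positive universal constants that may change from line to line.
\end{itemize}

Gases of this type are the standard stochastic models behind the inhomogeneous Boltzmann equation and Bird's simulation method. Their kinetic and hydrodynamic limits were studied in \cite{Cer,LP,Wag,Rez}, and for a related model in \cite{OVY}. Exponential relaxation is known for the linearized one-particle equation \cite{MN,Bri}, as part of the theory of hypocoercivity \cite{Vil09,DMS}. It is also known, uniformly in $N$, for mean-field Langevin systems \cite{GLWZ}, where every particle is in contact with a heat bath. We know of no earlier relaxation estimate, uniform in $N$, for a gas whose only randomness lies in local conservative collisions.

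\medskip

There are two obstacles. The first is that the norm of $S$ is at least of order $N$. The classical comparison between a damped flow and the undamped one \cite{Har}, used for the linear Boltzmann equation in \cite{HL}, therefore loses powers of $N$. Lemma \ref{lm:local} avoids this loss by using the fact that collisions of disjoint pairs commute. It is a continuous-time relative of the detectability lemma for quantum spin systems \cite{AALV}, and it borrows the commutation argument of \cite{AAV}.

The second obstacle is that, for small $\delta$, collisions nearly conserve the local mass, momentum and energy. Arbitrary nonlinear functions of these fields must then be controlled. To do so we perform a collision in one Galilean frame and undo it in another. This leaves all positions fixed and translates the local momenta and energies along a straight line. An inequality of Korn type shows that these lines point in all directions; Korn's inequality has a similar role in \cite{DV}. A duality argument in the style of H\"ormander \cite{Hor} then yields a Poincar\'e inequality. Related inequalities for Gaussian measures can be found in \cite{BCLM,CS}, and for log-concave measures in \cite{ALZ}.

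Section \ref{sec:results} states the results. Section \ref{sec:prop} proves a static inequality, Proposition \ref{prop:static}, and Section \ref{sec:thm} deduces the main theorem from it. In Section \ref{sec:slow} we construct slowly relaxing observables. Section \ref{sec:gap} treats kernels that are bounded below, and Section \ref{sec:conc} contains concluding remarks.

\section{Results}\label{sec:results}

The form $\cE$ vanishes on all functions of the positions, so it has no gap. Our first result says that a gap appears, up to a small error, once we add the collisions that take place one unit of time later. Put
\[
\chi_{ij}=\one\{1\le|v_i-v_j|\le4,\ |v_i+v_j|\le4\},\qquad H_{ij}=\one\{|x_i-x_j|\le\delta\}\,\chi_{ij}\,(I-Q_{ij}),
\]
\[
H_{ij}^s=U_sH_{ij}U_{-s},\qquad \cH_s(f)=\frac1m\sum_{i<j}\|H^s_{ij}f\|^2 .
\]
The indicators are unchanged by a collision of $i$ and $j$, so $H^s_{ij}$ is an orthogonal projection. It describes the move ``fly for time $s$, collide $i$ and $j$, fly back'', which involves no other particle. Note that $\cH_0\le\cE$.

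\begin{prop}[Two-time Poincar\'e inequality]\label{prop:static}
There is a universal constant $C_0$ with the following property. If $N\ge2$ and $N\delta^3\ge C_0\log N$, then every bounded measurable $f$ satisfies
\[
\|f-\Pi f\|^2\le C\big(\cE(f)+\cH_1(f)\big)+e^{-cN\delta^3}\|f\|_\infty^2 .
\]
\end{prop}

The main result of the paper is the dynamical version of this inequality.

\begin{Th}\label{Th:main}
Let $N\ge2$, $0<\delta\le1/4$ and $N\delta^3\ge C_0\log N$. For every $\nu>0$, every bounded measurable $f$ and every $t\ge0$,
\begin{equation}\label{eq:main}
\|e^{t\cL}f-\Pi f\|\le C\,e^{-ct/\tau}\,\|f-\Pi f\|+C(1+\nu)\,e^{-cN\delta^3}\,\|f\|_\infty .
\end{equation}
\end{Th}

\begin{rem}
No symmetry or smoothness is required of $f$. The adjoint of $\cL$ is obtained by reversing all velocities, so \eqref{eq:main} also holds for the probability densities that solve the master equation.
\end{rem}

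\begin{rem}
The range $\delta$ may exceed the interparticle distance $N^{-1/3}$ by only a factor of order $(\log N)^{1/3}$. This is the order at which the graph of interacting pairs becomes connected. If $\delta=N^{-a}$ with $0<a<1/3$ and $\nu$ grows at most polynomially, the coefficient of $\|f\|_\infty$ is smaller than every power of $N$.
\end{rem}

For large $\nu$ the torus is $\nu$ mean free paths wide, and $\tau$ is $\nu^2$ mean free times. This is the viscous time scale of the Navier--Stokes equations. The next theorem shows that it cannot be improved. It also shows that \eqref{eq:main} must have the form of a weak Poincar\'e estimate, in the sense of \cite{RW}.

\begin{Th}\label{Th:slow}
\textup{(a)} Assume the hypotheses of Theorem \ref{Th:main}, and let $\nu\le\min\{1/\delta,\sqrt m\}$. There is an observable $u\ne0$, symmetric in the particles, with $\Pi u=0$ and $\|u\|_\infty\le C\sqrt N\|u\|$, such that
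\[
\|e^{t\cL}u\|\ge\tfrac12\|u\|\qquad\text{for }0\le t\le c\tau .
\]
\textup{(b)} For all $N\ge2$, $0<\delta\le1/4$, $\nu>0$ and $t\ge0$, the operator $e^{t\cL}-\Pi$ has norm $1$ on $L^2(\PP)$.
\end{Th}

The states responsible for (b) consist of cold clusters that never meet. If every pair can collide, they cause no difficulty, and Kac's conjecture holds literally.

\begin{Th}\label{Th:gap}
Let $0<a\le1$, and let $\varphi:\TT\to[a,1/a]$ be even and measurable. In \eqref{eq:gen}, replace $m^{-1}\one\{|x_i-x_j|\le\delta\}$ by $N^{-1}\varphi(x_i-x_j)$. There are a universal $N_0$ and constants $C_a,c_a>0$ such that, for all $N\ge N_0$, $\nu>0$, $t\ge0$ and $f\in L^2(\PP)$,
\[
\|e^{t\cL}f-\Pi f\|\le C_a\,e^{-c_at/\tau}\,\|f-\Pi f\| .
\]
\end{Th}

\section{Proof of Proposition \ref{prop:static}}\label{sec:prop}

We write $\eps$ for any quantity bounded by $N^Ce^{-cm}$. Finitely many such quantities occur, and $C_0$ is chosen at the end so that all of them are at most $e^{-c'm}$ for a universal $c'>0$. In particular, $m$ and $N$ may be taken larger than any given universal constant. Functions will be bounded by $1$ and rates by powers of $N$, so an event of probability $\eps$ always contributes $\eps$ to our estimates.

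We use three published results.
\begin{itemize}
\item[(K)] \cite[Theorem 1.1 and the scaling relation preceding it]{CCL}. Let $n\ge2$ and $\gamma\in\{0,1\}$. Consider the uniform measure on the set of $n$ velocities in $\RR^3$ with given mean $p$ and given $T=\frac1n\sum|v_i-p|^2$. Then
\[
\frac1n\sum_{i<j}\EE\big[|v_i-v_j|^\gamma(f-Q_{ij}f)^2\big]\ge c\,T^{\gamma/2}\Var f .
\]
\item[(T)] \cite[Theorem 1.1]{Tro}. Let $Y_l$ be independent symmetric $d\times d$ random matrices with $0\le Y_l\le B$ and $\sum\EE Y_l\ge\lambda$. Then $\sum Y_l\ge\lambda/2$ with probability at least $1-d\,e^{-\lambda/(8B)}$.
\item[(BL)] \cite{BL}. A probability density $e^{-\Psi}$ with $\nabla^2\Psi\ge\lambda>0$ satisfies $\Var h\le\lambda^{-1}\EE|\nabla h|^2$.
\end{itemize}

Divide $\TT$ into $K=\lceil2/\delta\rceil^3$ equal cubic cells. Their diameter is less than $\delta$, and $\bar n=N/K$ lies between $m/27$ and $m/8$. Let $\psi(v)=(v,|v|^2)\in\RR^4$ and $\psi_0=(0,3)$. Let $n_k$ be the number of particles in cell $k$, and let $\Phi_k$ be the sum of $\psi(v_i)$ over them. The vector $\Phi=(\Phi_k)$ lies in the affine space $\cA=\{\sum_k\Phi_k=N\psi_0\}$, whose direction is $\cV=\{\xi\in(\RR^4)^K:\sum_k\xi_k=0\}$. We call $x$ \emph{regular} if $\bar n/2\le n_k\le2\bar n$ for all $k$. For regular $x$, let $\mu_x$ be the conditional law of $\Phi$ given $x$, and put
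\[
D(\Phi)=\max_k|\Phi_k/n_k-\psi_0| .
\]
Finally, let $\Pi_1f=\EE[f\mid x,\Phi]$ and $\Pi_2f=\EE[f\mid x]$. We will estimate $f-\Pi_1f$, $\Pi_1f-\Pi_2f$ and $\Pi_2f-\Pi f$ in turn.

\begin{lem}[Statistics of the cells]\label{lm:cells}
The configuration $x$ is regular with probability at least $1-\eps$. There is a universal $\eta\in(0,1/4]$ such that the following holds for regular $x$.
\begin{enumerate}
\item[(i)] $\mu_x(D>\eta/2)\le\eps$.
\item[(ii)] Suppose $D(\Phi)\le\eta$. Changing at most four of the $\Phi_k$ by bounded amounts, within $\cA$, changes the density of $\mu_x$ by a bounded factor. The conditional density of $(v_i,v_j)$ given $(x,\Phi)$ is at least $c$ on $\{|v_i|,|v_j|\le4\}$. The same lower bound holds for the unconditional density of $(v_i,v_j)$.
\item[(iii)] There is a probability density $\tilde\mu_x=e^{-\Psi}$ on $\cA$, with $\Psi$ smooth and $c/m\le\nabla^2\Psi\le C/m$, whose total variation distance to $\mu_x$ is at most $\eps$.
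\end{enumerate}
\end{lem}

\begin{proof}
Let $g_i$ be independent standard Gaussian vectors in $\RR^3$, with empirical mean $\bar g$. The velocities can be represented as
\begin{equation}\label{eq:gauss}
v_i=(g_i-\bar g)/\sqrt\vartheta,\qquad \vartheta=\frac1{3N}\sum_i|g_i-\bar g|^2,
\end{equation}
and $\vartheta$ is independent of $v$. Chernoff's bounds for binomial, Gaussian and $\chi^2$ variables, with a union bound over the cells, give the first claim. They also give (i) for any fixed $\eta>0$.

The law of $v$ is also the law of $g$ conditioned on $\sum\psi(g_i)=N\psi_0$. The sum of $n$ of the $\psi(g_i)$ has density
\[
\gamma_n(P,E)=a_n\,e^{-E/2}\big(E-|P|^2/n\big)_+^{(3n-5)/2},\qquad a_n^{-1}=(2\pi n)^{3/2}\,2^{3(n-1)/2}\,\Gamma\big(\tfrac{3(n-1)}2\big).
\]
Hence $\mu_x$ has density proportional to $\prod_k\gamma_{n_k}(\Phi_k)$ on $\cA$. Given $(x,\Phi)$, the velocities in different cells are independent and uniform on their spheres.

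Where $|(P,E)/n-\psi_0|\le1/2$, the quantity $E-|P|^2/n$ is of order $n$, and it changes by $O(1)$ when $n$ changes by $1$. Also $a_{n+1}/a_n$ is of order $n^{-3/2}$. So in this region $\nabla\log\gamma_n$ and $\log(\gamma_{n\pm1}/\gamma_n)$ are bounded. This gives the first part of (ii). If $i$ and $j$ lie in the same cell $k$, the conditional density of $(v_i,v_j)$ is their Gaussian density times
\[
\gamma_{n_k-2}\big(\Phi_k-\psi(v_i)-\psi(v_j)\big)/\gamma_{n_k}(\Phi_k).
\]
If they lie in different cells, it is a product of two such expressions with $n_k-1$ in place of $n_k-2$. The unconditional density is the case of a single cell. This proves (ii).

For (iii), write $-\log\gamma_n(ny)=n\,u_n(y)+\text{const}$, where
\[
u_n(p,E)=\frac E2-\frac{3n-5}{2n}\log(E-|p|^2).
\]
The Hessian of $u_n$ at $\psi_0$ is $\frac{3n-5}{2n}\,\mathrm{diag}(\frac23,\frac23,\frac23,\frac19)$. Let $q_n$ be the second order Taylor polynomial of $u_n$ at $\psi_0$. Let $\tilde u_n$ be $q_n$ plus the product of $u_n-q_n$ with a standard smooth cutoff, equal to $1$ within distance $\eta$ of $\psi_0$ and to $0$ beyond $2\eta$. The Hessian of this product is $O(\eta)$, uniformly in $n$. Fix $\eta$ so small that $c\le\nabla^2\tilde u_n\le C$, and set $\Psi=\sum_kn_k\tilde u_{n_k}(\Phi_k/n_k)+\text{const}$.

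The measures $\tilde\mu_x$ and $\mu_x$ are proportional on $\{D\le\eta\}$. Apply (BL) to $h=\min\{1,(2-2D/\eta)_+\}$, whose Lipschitz constant is at most $C/m$. Using (i) we get
\[
\tilde\mu_x(D\le\eta/2)\,\tilde\mu_x(D>\eta)\le\Var_{\tilde\mu_x}h\le C\,\tilde\mu_x(\eta/2<D\le\eta)\le\eps\,\tilde\mu_x(D\le\eta/2).
\]
So both measures give mass at least $1-\eps$ to a set on which they are proportional.
\end{proof}

A state is \emph{good} if $x$ is regular and $D(\Phi)\le\eta$. For a good state, every cell has temperature of order one and of order $m$ particles, all within distance $\delta$ of each other. Applying (K) with $\gamma=1$ in each cell and tensorizing, we obtain
\begin{equation}\label{eq:cellgap}
\|f-\Pi_1f\|^2\le C\,\cE(f)+\eps\qquad\text{for }|f|\le1 .
\end{equation}

The next lemma limits how fast collisions can increase $\cH_s$. It applies to any operator
\[
G=\sum_{i<j}r_{ij}(Q_{ij}-I),
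\]
where $r_{ij}=r_{ji}\in[0,N^C]$ depends only on $x_i$, $x_j$ and $|v_i-v_j|$, and where
\begin{equation}\label{eq:rate}
R_i:=\sum_{l\ne i}r_{il}\le C\quad\text{at good states with }|v_i|\le4 .
\end{equation}
We write $\cE_G(f)=-\langle f,Gf\rangle$. The operator $S$ is of this kind. Indeed, a ball of radius $\delta$ meets a bounded number of cells, and at a good state $\sum(1+|v_l|)\le Cm$ in each cell.

\begin{lem}[Locality]\label{lm:local}
For $|f|\le1$ and $0\le s\le1$,
\[
\frac1m\sum_{i<j}\langle H^s_{ij}f,Gf\rangle\le C\,\cH_s(f)^{1/2}\big(\cE_G(f)+\eps\big)^{1/2}.
\]
\end{lem}

\begin{proof}
For a given pair $i<j$, write $G=G'_{ij}+G''_{ij}$, where $G'_{ij}$ contains the terms that involve $i$ or $j$. The operator $G''_{ij}$ is nonpositive and commutes with the projection $H^s_{ij}$. Therefore
\[
\langle H^s_{ij}f,G''_{ij}f\rangle=\langle H^s_{ij}f,G''_{ij}H^s_{ij}f\rangle\le0 .
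\]
The function $H^s_{ij}f$ vanishes unless $I_{ij}=\chi_{ij}\one\{|x_i+sv_i-x_j-sv_j|\le\delta\}$ equals $1$. By the Cauchy--Schwarz inequality, it is enough to show that
\begin{equation}\label{eq:near}
\frac1m\sum_{i<j}\EE\big[I_{ij}|G'_{ij}f|^2\big]\le C\,\cE_G(f)+\eps .
\end{equation}
Let $\Gamma_i=\sum_{l\neq i}r_{il}(f-Q_{il}f)^2$, so that $\sum_i\EE\Gamma_i=2\cE_G(f)$. We have $|G'_{ij}f|^2\le2R_i\Gamma_i+2R_j\Gamma_j$. Hence the left side of \eqref{eq:near} is at most
\[
2\,\EE\sum_i\Big(\frac1m\sum_{j\ne i}I_{ij}\Big)R_i\Gamma_i .
\]
With probability at least $1-\eps$, the state $(x,v)$ is good and $x+sv$ is regular. On this event $\frac1m\sum_jI_{ij}\le C$. Moreover $I_{ij}=1$ forces $|v_i|\le4$, and then $R_i\le C$. This proves \eqref{eq:near}.
\end{proof}

As a first application we show that $\cH_1$ behaves well under conditional expectations.

\begin{lem}[Conditioning]\label{lm:cond}
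For $|f|\le1$ and $b\in\{1,2\}$,
\[
\cH_1(\Pi_bf)\le2\,\cH_1(f)+C\|f-\Pi_bf\|^2+\eps .
\]
\end{lem}

\begin{proof}
For $b=1$, let $G$ have rates $r_{ij}=m^{-1}\one\{x_i,x_j\text{ are in the same cell}\}$. For $b=2$, take $r_{ij}=1/N$. Both choices satisfy \eqref{eq:rate}. Put $u_t=e^{tG}f$, so that $|u_t|\le1$ and $\Pi_bu_t=\Pi_bf$. We apply (K) with $\gamma=0$ for each regular $x$, and find
\[
\|u_t-\Pi_bf\|^2\le e^{-2ct}\|f-\Pi_bf\|^2+\eps .
\]
In addition, $\int_n^{n+1}\cE_G(u_t)\,dt\le\frac12\|u_n-\Pi_bf\|^2$ for every integer $n\ge0$. Lemma \ref{lm:local} gives
\[
\frac{d}{dt}\cH_1(u_t)\le C\,\cH_1(u_t)^{1/2}\big(\cE_G(u_t)+\eps\big)^{1/2}.
\]
Integrate this up to time $J=\lceil m\rceil$ and sum the geometric series. The result is
\[
\cH_1(u_J)^{1/2}\le\cH_1(f)^{1/2}+C\|f-\Pi_bf\|+\eps .
\]
Finally, $\cH_1^{1/2}$ is a seminorm bounded by $N\|\cdot\|$, and $\|u_J-\Pi_bf\|\le\eps$.
\end{proof}

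We turn to functions of the cell momenta and energies. We will need the following inequality, whose constant does not depend on the dimension.

\begin{lem}[Jumps in prescribed directions]\label{lm:dir}
Let $B,m\ge1$. Let $\mu=e^{-\Psi}$ be a probability density on a Euclidean space, with $\Psi$ smooth and $(Bm)^{-1}\le\nabla^2\Psi\le B/m$. Let $\rho$ be a finite measure on $\{|\theta|\le B\}$ such that $\Lambda:=\int\theta\otimes\theta\,\rho(d\theta)\ge m/B$. Then for every bounded measurable $F$,
\[
\Var_\mu F\le C_B\int\rho(d\theta)\int_0^1\EE_\mu\big|F(\cdot+t\theta)-F\big|^2dt ,
\]
where $C_B$ depends only on $B$.
\end{lem}

\begin{proof}
In this proof, expectations and norms refer to $\mu$. We may discard the point $\theta=0$. Let $\partial_\theta=\theta\cdot\nabla$, let $\partial_\theta^*=-\partial_\theta+\partial_\theta\Psi$ be its adjoint, and let $\cD=\int\partial_\theta^*\partial_\theta\,\rho(d\theta)$. For $u\in C_c^\infty$ with Hessian $u''$, integration by parts gives
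\begin{align*}
\|\cD u\|^2&=\EE\tr(\Lambda u''\Lambda u'')+\EE\,\nabla^2\Psi(\Lambda\nabla u,\Lambda\nabla u)\ \ge\ \frac mB\,\EE\tr(u''\Lambda u'')+\frac1{B^2}\,\EE\,\nabla u\cdot\Lambda\nabla u,\\
\|\partial_\theta^*\partial_\theta u\|^2&=\EE(\partial_\theta^2u)^2+\EE\big[\partial_\theta^2\Psi\,(\partial_\theta u)^2\big]\ \le\ |\theta|^2\Big(\EE|u''\theta|^2+\frac Bm\,\EE(\partial_\theta u)^2\Big).
\end{align*}
Together these imply
\[
\int\frac{m}{|\theta|^2}\,\|\partial_\theta^*\partial_\theta u\|^2\,\rho(d\theta)\le B^3\|\cD u\|^2 .
\]
Let $\Var_\theta$ denote the conditional variance along lines parallel to $\theta$. On each such line $\partial_\theta^*\partial_\theta u$ has conditional mean zero. Hence, by Cauchy--Schwarz,
\[
\big(\EE[F\,\cD u]\big)^2\le B^3\|\cD u\|^2\int\frac{|\theta|^2}{m}\,\EE\Var_\theta F\ \rho(d\theta).
\]
The functions $\cD u$ are dense among the mean zero functions in $L^2(\mu)$. To see this, let $h$ be orthogonal to all of them. By ellipticity $h$ is smooth and $\cD h=0$. Then $\|\Lambda^{1/2}\nabla(\zeta h)\|=\|h\Lambda^{1/2}\nabla\zeta\|$ for every cutoff $\zeta$, and letting $\zeta\uparrow1$ shows that $h$ is constant. We conclude that
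\begin{equation}\label{eq:frame}
\Var_\mu F\le B^3\int\frac{|\theta|^2}{m}\,\EE\Var_\theta F\ \rho(d\theta).
\end{equation}

Now fix a smooth probability density $\kappa$ supported in $(0,1)$. Put
\[
\tilde F=\int\kappa(t)F(\cdot+t\theta)\,dt,\qquad Z=\int_0^1|F(\cdot+t\theta)-F|^2dt .
\]
Since $\partial_\theta\tilde F=-\int\kappa'(t)\big(F(\cdot+t\theta)-F\big)dt$, we have $|\tilde F-F|^2+|\partial_\theta\tilde F|^2\le CZ$. Applying (BL) to $\tilde F$ on each line gives
\[
\EE\Var_\theta F\le C\big(1+Bm/|\theta|^2\big)\EE Z\le C_B\,m|\theta|^{-2}\,\EE Z .
\]
Inserting this in \eqref{eq:frame} proves the lemma.
\end{proof}

We now identify the directions that the gas provides. Fix $i\ne j$ and $\sigma\in S^2$, and write
\[
v_i=V+w/2,\qquad v_j=V-w/2,\qquad w^*=|w|\sigma .
\]
The move associated with $H^1_{ij}$ is allowed when $|x_i-x_j+w|\le\delta$, $1\le|w|\le4$ and $|V|\le2$. It removes two particles ($\alpha=1,2$) and inserts two ($\alpha=3,4$). These have positions $y_\alpha$ and velocities $V+u_\alpha$, and we attach signs $s_\alpha$ to them:
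\[
\begin{array}{c|cccc}
\alpha&1&2&3&4\\\hline
s_\alpha&-1&-1&+1&+1\\
y_\alpha&x_i&x_j&x_i+\frac12(w-w^*)&x_j-\frac12(w-w^*)\\[2pt]
u_\alpha&\frac12w&-\frac12w&\frac12w^*&-\frac12w^*
\end{array}
\]
For $z\in\RR^4$, let $[z]_y\in(\RR^4)^K$ have entry $z$ in the cell containing $y$, and zero elsewhere. The move sends $(x,\Phi)$ to $(x^*,\Phi+\Theta(V))$, where
\[
\Theta(V)=\sum_\alpha s_\alpha[\psi(V+u_\alpha)]_{y_\alpha}.
\]
The essential point is that the new configuration $x^*$ does not depend on $V$. For a coordinate vector $\be$ of $\RR^3$ and $t\in\RR$ we have
\begin{equation}\label{eq:boost}
\Theta(V+t\be/2)-\Theta(V-t\be/2)=t\theta,\qquad \theta:=\sum_\alpha s_\alpha\big[\big(\be,\ 2\be\cdot(V+u_\alpha)\big)\big]_{y_\alpha}\in\cV .
\end{equation}
Let $\lambda_x$ be the measure on the parameters $(i,j,w,\sigma)$, $i\neq j$, given by counting measure in $(i,j)$ times
\[
\frac1m\,\one\{|x_i-x_j+w|\le\delta,\ 1\le|w|\le4\}\,dw\,d\sigma .
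\]
Let $\rho_x$ be the image, under the map $\theta$, of the product of $\lambda_x$, Lebesgue measure on $\{|V|\le1\}$, and counting measure in $\be$. For each pair, the allowed $w$ fill a volume at most $C\delta^3$. So $\rho_x$ has mass at most $CN$, and it is supported in $\{|\theta|\le C\}$.

\begin{lem}[An inequality of Korn type]\label{lm:korn}
With probability at least $1-\eps$, the matrix $\Lambda_x=\int\theta\otimes\theta\,\rho_x(d\theta)$ satisfies $\Lambda_x\ge cm$ on $\cV$.
\end{lem}

\begin{proof}
We have $\Lambda_x=\frac1m\sum_{i\ne j}Y(x_i,x_j)$, with $0\le Y\le C\delta^3$. We first bound $\EE Y$ from below. Identify $\xi\in\cV$ with a pair of step functions $b:\TT\to\RR^3$ and $\beta:\TT\to\RR$. They have mean zero, and $\|b\|_2^2+\|\beta\|_2^2=|\xi|^2/K$. For fixed $w$, the substitution
\begin{equation}\label{eq:sub}
x_i=p-w/2,\qquad x_j=p+w/2-\zeta
\end{equation}
preserves Lebesgue measure on $\TT^2$. It turns the range condition into $|\zeta|\le\delta$, and it gives $y_3=p-w^*/2$ and $y_4=p+w^*/2-\zeta$. Let $\mathbf E$ be the average over independent uniform choices of $p\in\TT$, $|\zeta|\le\delta$, $1\le|w|\le4$, $\sigma\in S^2$ and $|V|\le1$. Then
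\[
\xi\cdot(\EE Y)\xi=c\,\delta^3\,\mathcal I,\qquad \mathcal I=\mathbf E\Big|\sum_\alpha s_\alpha\big(b(y_\alpha)+2\beta(y_\alpha)(V+u_\alpha)\big)\Big|^2 .
\]

We claim that every mean zero $h\in L^2(\TT)$ satisfies
\begin{equation}\label{eq:rect}
\mathbf E\Big|\sum_\alpha s_\alpha h(y_\alpha)\Big|^2\ge c\|h\|_2^2 .
\end{equation}
By Parseval's identity in $p$, it suffices to take $h(y)=e^{2\pi\mathrm i\,z\cdot y}$ with $z\in\ZZ^3\setminus\{0\}$. For this $h$,
\[
\Big|\sum_\alpha s_\alpha h(y_\alpha)\Big|=2\,\big|\cos\big(\pi z\cdot(w^*-\zeta)\big)-\cos\big(\pi z\cdot(w-\zeta)\big)\big| .
\]
Given $|w|$, the variables $\pi z\cdot w$ and $\pi z\cdot w^*$ are independent and uniform on an interval of length at least $2\pi$. Complete periods fill at least half of this interval, so each cosine has conditional variance at least $1/4$. This proves \eqref{eq:rect}.

The variable $V$ is centered and independent of the $y_\alpha$ and $u_\alpha$. Therefore
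\[
\mathcal I=\mathbf E\Big|\sum_\alpha s_\alpha\big(b(y_\alpha)+2\beta(y_\alpha)u_\alpha\big)\Big|^2+4\,\mathbf E|V|^2\ \mathbf E\Big|\sum_\alpha s_\alpha\beta(y_\alpha)\Big|^2 .
\]
The second term and \eqref{eq:rect} give $\|\beta\|_2^2\le C\mathcal I$. Each $y_\alpha$ is uniform on $\TT$ and $|u_\alpha|\le2$, so the first term and \eqref{eq:rect} give $\|b\|_2^2\le C\mathcal I+C\|\beta\|_2^2$. Thus $\EE Y\ge c\,\delta^3/K$ on $\cV$.

Now fix $\lfloor N/2\rfloor$ disjoint ordered pairs $(i,j)$. The matrices $Y(x_i,x_j)$ for these pairs are independent. By (T), their sum is at least $cm/K$, except with probability $4Ke^{-cN/K}\le\eps$. By Markov's inequality, with probability at least $1-\eps$ this bound holds for at least half of all choices of the pairs. We average over these choices, as in \cite{Hoe}. Since $Y\ge0$, we get $\sum_{i\ne j}Y(x_i,x_j)\ge cNm/K$. Hence $\Lambda_x\ge cN/K\ge cm$.
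\end{proof}

\begin{lem}[Momenta and energies]\label{lm:hydro}
If $F=F(x,\Phi)$ and $|F|\le1$, then $\|F-\Pi_2F\|^2\le C\,\cH_1(F)+\eps$.
\end{lem}

\begin{proof}
Take a Borel version of $F$, and extend it by zero to all $\Phi\in\cA$. For regular $x$ and parameters $(i,j,w,\sigma)$, let
\[
J(V)=\int_{D\le\eta}\big|F(x^*,\Phi+\Theta(V))-F(x,\Phi)\big|^2\mu_x(d\Phi).
\]
The quantity $2\|H^1_{ij}F\|^2$ is the mean square increment of $F$ under the allowed moves of the pair $i,j$. By Lemma \ref{lm:cells}(ii), the conditional density of $(V,w)$ given a good $(x,\Phi)$ is at least $c$ on the allowed set. Hence
\begin{equation}\label{eq:J}
\EE\Big[\one\{x\text{ regular}\}\int d\lambda_x\int_{|V|\le2}J(V)\,dV\Big]\le C\,\cH_1(F).
\end{equation}

Let $|V|\le1$, $0\le t\le1$ and $V_\pm=V\pm t\be/2$. By \eqref{eq:boost}, the move from $(x,\Phi)$ with parameter $V_+$ and the move from $(x,\Phi+t\theta)$ with parameter $V_-$ end at the same point. If $D(\Phi)\le\eta/2$, then $D(\Phi+t\theta)\le\eta$, and the densities of $\mu_x$ at these two points are comparable by Lemma \ref{lm:cells}(ii). So the triangle inequality gives
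\[
\int_{D\le\eta/2}\big|F(x,\Phi+t\theta)-F(x,\Phi)\big|^2\mu_x(d\Phi)\le C\big(J(V_+)+J(V_-)\big).
\]
We integrate over all the parameters and use \eqref{eq:J}:
\begin{equation}\label{eq:jumps}
\EE\Big[\one\{x\text{ regular}\}\int\rho_x(d\theta)\int_0^1dt\int_{D\le\eta/2}\big|F(x,\Phi+t\theta)-F(x,\Phi)\big|^2\mu_x(d\Phi)\Big]\le C\,\cH_1(F).
\end{equation}

With probability at least $1-\eps$, the configuration $x$ is regular and $\Lambda_x\ge cm$. For such $x$, apply Lemma \ref{lm:dir} to $\tilde\mu_x$ and $\rho_x$. By Lemma \ref{lm:cells}(i) and (iii), we may then replace $\tilde\mu_x$ by $\mu_x$ on both sides, and restrict the integral on the right to $\{D\le\eta/2\}$. The cost is $\eps$, because $\rho_x$ has mass at most $CN$. Averaging over $x$ and using \eqref{eq:jumps} bounds $\EE\Var_{\mu_x}F$, and hence $\|F-\Pi_2F\|^2$, by $C\,\cH_1(F)+\eps$.
\end{proof}

It remains to treat functions of the positions alone.

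\begin{lem}[Positions]\label{lm:pos}
If $h=h(x)$ is in $L^2$, then $\|h-\Pi h\|^2\le C\,\cH_1(h)$.
\end{lem}

\begin{proof}
Let $q$ be a $2\ZZ^3$-periodic function on $\RR^3$, and let $\Var q$ be its variance over a period cell. We first show that
\begin{equation}\label{eq:per}
\Var q\le C\,\mathcal J,\qquad \mathcal J=\int_{1\le|w|\le4}\int_{S^2}\big|q(|w|\sigma)-q(w)\big|^2d\sigma\,dw .
\end{equation}
Let $\bar q(r)$ be the mean of $q$ on the sphere $|w|=r$. On the shell $1\le|w|\le4$, the squared $L^2$ distance between $q(w)$ and $\bar q(|w|)$ is at most $C\mathcal J$. Put $r=|w|$ and $r'=|w-2\be_1|$. The image of $dw$ under $w\mapsto(r,r')$ is $\pi rr'\,dr\,dr'$ on $\{|r-r'|<2<r+r'\}$. Since $q(w)=q(w-2\be_1)$, it follows that
\[
\iint_{(1,4)^2,\ |r-r'|<2}|\bar q(r)-\bar q(r')|^2\,dr\,dr'\le C\mathcal J .
\]
Thus $\bar q$ is within $C\sqrt{\mathcal J}$ of a constant in $L^2(1,3)$ and in $L^2(2,4)$, and therefore in $L^2(1,4)$. The shell contains the period cell $[1,3]\times[-1,1]^2$, so \eqref{eq:per} follows.

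Let $M_{ij}h$ be the average of $h$ over the shifts $(x_i,x_j)\mapsto(x_i-u,x_j+u)$ with $u\in\TT$. In $\|H^1_{ij}h\|^2$, bound the density of $(v_i,v_j)$ from below by Lemma \ref{lm:cells}(ii), and make the substitution \eqref{eq:sub}. For fixed $p$, $\zeta$ and other positions, $h$ becomes a $2\ZZ^3$-periodic function of $w$, and the move replaces $w$ by $w^*$. So \eqref{eq:per} gives $\|H^1_{ij}h\|^2\ge c\,\delta^3\|h-M_{ij}h\|^2$, and
\[
\cH_1(h)\ge\frac cN\sum_{i<j}\|h-M_{ij}h\|^2 .
\]
The right side is diagonal in the Fourier basis $\exp(2\pi\mathrm i\sum_lz_l\cdot x_l)$, with eigenvalue $\frac cN\#\{i<j:z_i\ne z_j\}$. This is at least $c(N-1)/N$ unless all the $z_l$ are equal. The basis functions with all $z_l$ equal span the functions of $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:static}]
We may assume $|f|\le1$. Let $F=\Pi_1f$, $h=\Pi_2F$ and $\mathcal R=\cE(f)+\cH_1(f)+\eps$. Equation \eqref{eq:cellgap} and Lemmas \ref{lm:cond}, \ref{lm:hydro}, \ref{lm:cond} and \ref{lm:pos}, used in this order, show that each of
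\[
\|f-F\|^2,\qquad \cH_1(F),\qquad \|F-h\|^2,\qquad \cH_1(h),\qquad \|h-\Pi h\|^2
\]
is at most $C\mathcal R$. Since $\Pi h=\Pi f$, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{Th:main}}\label{sec:thm}

The idea is that $\cH_1$, evaluated at time $t$, measures the collisions that could have happened at time $t-1$. Lemma \ref{lm:local} lets us carry this information forward in time with no loss in $N$.

Replacing $f$ by $(f-\Pi f)/(2\|f\|_\infty)$, we may assume that $\Pi f=0$ and $|f|\le1$. Then $f_t=e^{t\cL}f$ has the same two properties. The operator $S$ is bounded for fixed $N$, so $U_{-t}f_t$ is continuously differentiable in $L^2$, with derivative $\nu U_{-t}Sf_t$. Consequently
\begin{equation}\label{eq:energy}
\|f_0\|^2-\|f_t\|^2=2\nu\int_0^t\cE(f_s)\,ds .
\end{equation}
Since $\cH_s(f_s)=\frac1m\sum_{i<j}\|H_{ij}U_{-s}f_s\|^2$, Lemma \ref{lm:local} with $G=S$ gives, for $0\le s\le1$,
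\[
\frac{d}{ds}\cH_s(f_s)=\frac{2\nu}m\sum_{i<j}\langle H^s_{ij}f_s,Sf_s\rangle\le C\nu\,\cH_s(f_s)^{1/2}\big(\cE(f_s)+\eps\big)^{1/2}.
\]
We integrate this, use $\cH_0\le\cE$, and shift the origin of time. For every $t\ge1$ we obtain
\begin{equation}\label{eq:carry}
\cH_1(f_t)\le2\,\cE(f_{t-1})+C\nu^2\int_{t-1}^t\big(\cE(f_s)+\eps\big)\,ds .
\end{equation}

For $1\le t\le2$, Proposition \ref{prop:static} gives
\[
\|f_2\|^2\le\|f_t\|^2\le C\big(\cE(f_t)+\cH_1(f_t)\big)+\eps .
\]
Insert \eqref{eq:carry}, integrate over $t\in[1,2]$, and use \eqref{eq:energy}. With $b=C(1+\nu^2)\eps$, the result is
\[
\|f_2\|^2\le C(1+\nu^2)\int_0^2\cE(f_s)\,ds+b\le C\tau\big(\|f_0\|^2-\|f_2\|^2\big)+b .
\]
Equivalently,
\[
\|f_2\|^2-b\le\frac{C\tau}{1+C\tau}\big(\|f_0\|^2-b\big).
\]
The same inequality holds on every interval $[2n,2n+2]$. Hence
\[
\|f_{2n}\|^2\le\Big(1-\frac1{1+C\tau}\Big)^n\|f_0\|^2+b .
\]
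Since $\tau\ge2$ and $\|f_t\|$ is nonincreasing, this proves \eqref{eq:main}. \hfill$\square$

\section{Construction of slowly relaxing observables}\label{sec:slow}

In this section we prove Theorem \ref{Th:slow}. For part (a) we use the stress when collisions are rare, and a shear wave when they are frequent. We write $A=\sum_iv_i\cdot\nabla_{x_i}$, and $v_{i,1},v_{i,2}$ for the first two components of $v_i$.

\begin{proof}[Proof of \textup{(a)}]
Let $u$ be smooth and $u_t=e^{t\cL}u$. We have $\frac d{dt}\langle u_t,u\rangle=\langle u_t,-Au+\nu Su\rangle$. By \eqref{eq:energy}, $\int_0^t\cE(u_s)^{1/2}ds\le\sqrt{t/\nu}\,\|u\|$. Therefore
\begin{equation}\label{eq:slow}
\big|\langle u_t,u\rangle-\|u\|^2\big|\le\sqrt{\nu t}\;\cE(u)^{1/2}\|u\|+\int_0^t|\langle u_s,Au\rangle|\,ds .
\end{equation}
It suffices to make the right side at most $\frac12\|u\|^2$. Both choices of $u$ below satisfy $\Pi u=0$, $\|u\|_\infty\le3N$ and $cN\le\|u\|^2\le CN$. The last property follows from \eqref{eq:gauss}, which also shows that each moment of $v_i$ is bounded uniformly in $N$.

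If $\nu\le1$, take $u=\sum_iv_{i,1}v_{i,2}$. Then $Au=0$ and $\cE(u)\le CN$. The right side of \eqref{eq:slow} is at most $C\sqrt{\nu t}\,\|u\|^2$, which is small enough for $t\le c/\nu$.

If $\nu\ge1$, take $u=\sum_iv_{i,2}\cos(2\pi x_{i,1})$. Conservation of momentum gives $|u-Q_{ij}u|\le C|x_i-x_j||v_i-v_j|$, so $\cE(u)\le C\delta^2N$. Next,
\[
Au=-2\pi\sum_iv_{i,1}v_{i,2}\sin(2\pi x_{i,1}),\qquad \|Au\|^2\le CN .
\]
Let $\bar v_k$ be the mean velocity in a nonempty cell $k$. By rotation invariance within each cell,
\[
\Pi_1Au=\sum_kd_k\,\bar v_{k,1}\bar v_{k,2},\qquad\text{with }d_k=d_k(x)\text{ and }|d_k|\le2\pi n_k .
\]
Given $x$, the vectors $(\sqrt\vartheta\,\bar v_{k,1})_k$ and $(\sqrt\vartheta\,\bar v_{k,2})_k$ obtained from \eqref{eq:gauss} are independent centered Gaussian vectors. Each has covariance $\one\{k=l\}/n_k-1/N$. Since $\vartheta$ is independent of $v$ and $\EE\vartheta^2\ge c$, it follows that $\|\Pi_1Au\|^2\le C(K+1)\le CN/m$. Together with \eqref{eq:cellgap}, this gives
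\[
|\langle u_s,Au\rangle|\le\|u_s-\Pi_1u_s\|\,\|Au\|+\|u_s\|\,\|\Pi_1Au\|\le C\sqrt N\,\cE(u_s)^{1/2}+CN/\sqrt m .
\]
So the right side of \eqref{eq:slow} is at most
\[
C\Big(\delta\sqrt{\nu t}+\sqrt{t/\nu}+t/\sqrt m\Big)\|u\|^2 .
\]
Because $\nu\le\min\{1/\delta,\sqrt m\}$, this is at most $\frac12\|u\|^2$ for $t\le c\nu$.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
The norm is at most $1$, since $e^{t\cL}-\Pi=e^{t\cL}(I-\Pi)$. Put $N-1$ particles at the origin with velocity $a\be_1$, where $a^2=3/(N-1)$. Put the last particle at $\frac12\be_2$ with velocity $-(N-1)a\be_1$. Let $B_r\subset\Omega$ be the ball of radius $r$ around this state. Fix $N,\delta,\nu,t$ and let $r\to0$.

Along a free flight of duration $t$ started in $B_r$, the last particle stays farther than $1/4$ from the others, and the others have relative speeds $O(r)$. The probability of a collision before time $t$ is therefore $o(1)$, uniformly on $B_r$. Let $f=U_{-t}\one_{B_r}$. Then $e^{t\cL}f\ge(1-o(1))\one_{B_r}$, so $\|e^{t\cL}f\|\ge(1-o(1))\|f\|$. On the other hand, $f$ vanishes unless $v$ lies in a set of probability $o(1)$, and $v$ is independent of $X$. Hence $\Pi f\le o(1)$ uniformly, and $\|\Pi f\|^2=\langle f,\Pi f\rangle=o(\|f\|^2)$.
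\end{proof}

\section{Proof of the Spectral Gap}\label{sec:gap}

We prove Theorem \ref{Th:gap} by checking that no exceptional events are needed. Constants may now depend on $a$. Define $\cH_s$ with $\delta=1/4$, so that $m=N/64$, and let $S$ and $\cE$ refer to the kernel $\varphi$. Then $\cH_0\le C\cE$.

At every state we have $\frac1m\sum_jI_{ij}\le64$. At every state with $|v_i|\le4$ we have
\[
R_i\le\frac{C}{N}\sum_l\big(|v_i|+|v_l|\big)\le C .
\]
So Lemma \ref{lm:local} holds with $\eps=0$ for all $f\in L^2$, both for $G=S$ and for the rates $r_{ij}=1/N$. For the latter rates, (K) gives a gap at every $x$. Letting $J\to\infty$ in the proof of Lemma \ref{lm:cond}, we obtain that lemma for $b=2$ with $\eps=0$.

Since $\varphi\ge a$, (K) with $\gamma=1$ gives $\|f-\Pi_2f\|^2\le C\cE(f)$. Lemma \ref{lm:pos} has no error term and needs only $N\ge N_0$. Combining these facts,
\[
\|f-\Pi f\|^2\le C\big(\cE(f)+\cH_1(f)\big)\qquad\text{for all }f\in L^2(\PP).
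\]
The argument of Section \ref{sec:thm} now applies with $\eps=0$. \hfill$\square$

\section{Conclusion}\label{sec:conc}

Theorem \ref{Th:main} shows that Kac's picture survives when transport and local conservation laws are put back into his model. Up to a very small error, the $L^2$ relaxation time depends on the size of the box in mean free paths, and not on the number of particles or the range of the collisions. Theorem \ref{Th:slow} shows that this time is the viscous one and that the error cannot be dropped. The proof does not use the kinetic limit and does not linearize the observable.

Several questions remain open. Like Kac's original conjecture, our estimates are in $L^2$. They do not give a relaxation time independent of $N$ for data that are macroscopically far from equilibrium, whose norms are exponentially large in $N$. Such a result would seem to require an entropic form of Lemma \ref{lm:local} and Proposition \ref{prop:static}. The condition $N\delta^3\ge C_0\log N$ excludes the Boltzmann--Grad scaling $N\delta^2\approx1$, in which a typical particle has no neighbor at a given instant and \eqref{eq:cellgap} fails. It would also be interesting to know whether the best rate in \eqref{eq:main}, for symmetric observables, converges to the spectral gap of the linearized Boltzmann equation on the torus.

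\begin{thebibliography}{99}\small

\bibitem{AALV} D. Aharonov, I. Arad, Z. Landau, U. Vazirani, The detectability lemma and quantum gap amplification, Proc. STOC (2009).
\bibitem{AAV} A. Anshu, I. Arad, T. Vidick, A simple proof of the detectability lemma and spectral gap amplification, arXiv:1602.01210.
\bibitem{ALZ} F. Ascolani, H. Lavenant, G. Zanella, Entropy contraction of the Gibbs sampler under log-concavity, arXiv:2410.00858.
\bibitem{BCLM} F. Barthe, D. Cordero-Erausquin, M. Ledoux, B. Maurey, Correlation and Brascamp--Lieb inequalities for Markov semigroups, Int. Math. Res. Not. (2011).
\bibitem{BL} H. J. Brascamp, E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, J. Funct. Anal. 22 (1976).
\bibitem{Bri} M. Briant, From the Boltzmann equation to the incompressible Navier--Stokes equations on the torus: a quantitative error estimate, J. Differential Equations 259 (2015).
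\bibitem{CS} P. Caputo, J. Salez, Entropy factorization via curvature, arXiv:2407.13457.
\bibitem{CCL03} E. Carlen, M. C. Carvalho, M. Loss, Determination of the spectral gap for Kac's master equation and related stochastic evolution, Acta Math. 191 (2003).
\bibitem{CCL} E. Carlen, M. C. Carvalho, M. Loss, Spectral gaps for reversible Markov processes with chaotic invariant measures: the Kac process with hard sphere collisions in three dimensions, Ann. Probab. 48 (2020); arXiv:1812.03874.
\bibitem{CGL} E. Carlen, J. Geronimo, M. Loss, Determination of the spectral gap in the Kac model for physical momentum and energy-conserving collisions, SIAM J. Math. Anal. 40 (2008).
\bibitem{Cer} C. Cercignani, The Grad limit for a system of soft spheres, Comm. Pure Appl. Math. 36 (1983).
\bibitem{DV} L. Desvillettes, C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, Invent. Math. 159 (2005).
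\bibitem{DMS} J. Dolbeault, C. Mouhot, C. Schmeiser, Hypocoercivity for linear kinetic equations conserving mass, Trans. Amer. Math. Soc. 367 (2015).
\bibitem{Ein} A. Einav, On Villani's conjecture concerning entropy production for the Kac master equation, Kinet. Relat. Models 4 (2011).
\bibitem{GWX} F. Gao, S. Wang, X. Xia, Villani's conjecture for Kac's walk, arXiv:2609.22675.
\bibitem{GLWZ} A. Guillin, W. Liu, L. Wu, C. Zhang, The kinetic Fokker--Planck equation with mean field interaction, J. Math. Pures Appl. 150 (2021).
\bibitem{HL} D. Han-Kwan, M. L\'eautaud, Geometric analysis of the linear Boltzmann equation I. Trend to equilibrium, Ann. PDE 1 (2015).
\bibitem{Har} A. Haraux, Une remarque sur la stabilisation de certains syst\`emes du deuxi\`eme ordre en temps, Portugal. Math. 46 (1989).
\bibitem{Hoe} W. Hoeffding, Probability inequalities for sums of bounded random variables, J. Amer. Statist. Assoc. 58 (1963).
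\bibitem{Hor} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, Acta Math. 113 (1965).
\bibitem{JM} V. Jain, C. Mizgerd, Total variation cutoff for Kac's walk on the sphere, arXiv:2607.13401.
\bibitem{Jan} E. Janvresse, Spectral gap for Kac's model of Boltzmann equation, Ann. Probab. 29 (2001).
\bibitem{Kac} M. Kac, Foundations of kinetic theory, Proc. Third Berkeley Symp. Math. Statist. Probab., vol. III (1956).
\bibitem{LP} M. Lachowicz, M. Pulvirenti, A stochastic system of particles modelling the Euler equation, Arch. Rational Mech. Anal. 109 (1990).
\bibitem{Mas} D. Maslen, The eigenvalues of Kac's master equation, Math. Z. 243 (2003).
\bibitem{MM} S. Mischler, C. Mouhot, Kac's program in kinetic theory, Invent. Math. 193 (2013).
\bibitem{MN} C. Mouhot, L. Neumann, Quantitative perturbative study of convergence to equilibrium for collisional kinetic models in the torus, Nonlinearity 19 (2006).
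\bibitem{OVY} S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, Comm. Math. Phys. 155 (1993).
\bibitem{PS} N. Pillai, A. Smith, Kac's walk on $n$-sphere mixes in $n\log n$ steps, Ann. Appl. Probab. 27 (2017).
\bibitem{Rez} F. Rezakhanlou, Boltzmann--Grad limits for stochastic hard sphere models, Comm. Math. Phys. 248 (2004).
\bibitem{RW} M. R\"ockner, F.-Y. Wang, Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups, J. Funct. Anal. 185 (2001).
\bibitem{Tos} H. Tossounian, Equilibration in the Kac model using the GTW metric $d_2$, arXiv:1610.09601.
\bibitem{Tro} J. Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput. Math. 12 (2012).
\bibitem{Vil03} C. Villani, Cercignani's conjecture is sometimes true and always almost true, Comm. Math. Phys. 234 (2003).
\bibitem{Vil09} C. Villani, Hypocoercivity, Mem. Amer. Math. Soc. 202 (2009).
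\bibitem{Wag} W. Wagner, A convergence proof for Bird's direct simulation Monte Carlo method for the Boltzmann equation, J. Stat. Phys. 66 (1992).

\end{thebibliography}

\end{document}
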